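\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\supp}{\operatorname{Supp}}

\title[Siegel--Picard type theorems]{Siegel--Picard type theorems for arbitrary families of divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study entire curves and integral points with respect to arbitrary families of divisors on a projective variety of dimension $n$, without assuming that their classes are proportional. We show that Levin's Main Siegel-type and Main Picard-type Conjectures are false, and we prove two theorems in their place. The first is a second main theorem and a subspace theorem for nef divisors in terms of Quang's distributive constant $\Delta$. It bounds the total defect of big and nef divisors by $2n\Delta$, and this bound is optimal. The second says that $l\sqrt{8n}$ big divisors, at most $l$ through any point, force degeneracy, where the known bound was $2ln$. In particular, integral points on the complement of more than $2n^{3/2}$ ample divisors in general position are finite. The previous bound was $2n^2$.
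\end{abstract}

\maketitle

\section{Introduction and Results}

Let $X$ be a projective variety of dimension $n\ge1$, defined over $\C$ or over a number field $k$. Let $D_1,\ldots,D_q$ be nonzero effective Cartier divisors on $X$. They are allowed to have common components. For $1\le j\le n$, let $t_j$ be the largest number of indices $i$ such that $\supp D_i$ contains one and the same subvariety of codimension $j$, over the algebraic closure. Then $t_1\le\cdots\le t_n$. We put
$$l=t_n,\qquad \Delta=\max_{1\le j\le n}\frac{t_j}{j}.$$
Thus $l$ is the largest number of divisors through a point, and $\Delta$ is the \textit{distributive constant} of S. D. Quang \cite{Q}. The family is in \textit{general position} if $\Delta=1$.

The symbol ``$\|$'' marks an assertion valid for all $r>0$ outside a set of finite measure. An assertion holds \textit{for almost all $x$} if there is a proper Zariski closed set $Z\subset X$ with the following property: for every finite extension $k'/k$ and every finite set $S$ of places of $k'$, it holds for all but finitely many $x\in X(k')\setminus Z$. The remaining notation is recalled in Section 2.

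In 2020, Quang extended the theorems of J.-H. Evertse and R. Ferretti \cite{EF} and of M. Ru \cite{Ru} to arbitrary families of hypersurfaces. In its untruncated form, his analytic result reads as follows.

\vskip0.2cm
\noindent
\textbf{Theorem A} (cf. \cite{Q}). {\it Let $X\subset\P^N(\C)$ be smooth, let $D_i$ be cut out by a hypersurface of degree $d_i$, and let $f:\C\to X$ have Zariski dense image. Then, for every $\epsilon>0$,
$$\Bigl\|\ \sum_{i=1}^q\frac1{d_i}m_f(r,D_i)\le(\Delta(n+1)+\epsilon)T_f(r).$$}

Hence the total defect is at most $\Delta(n+1)$. G. Heier and A. Levin \cite{HL2} generalized this theorem to weighted sums and closed subschemes, with Seshadri constants in place of $1/d_i$. For divisors whose classes are far from proportional, the Seshadri constants are small, and these results give no bound on the total defect in terms of $n$ and $\Delta$.

For such divisors, Levin proposed in 2009 that the number $l$ governs the degeneracy. Here $\kappa(D)$ denotes the Iitaka dimension.

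\vskip0.2cm
\noindent
\textbf{Conjecture B} (Main Siegel-type and Picard-type Conjectures, \cite[Conjectures 5.1A, 5.1B]{L}). {\it Suppose that no $l+1$ of the $D_i$ have a common point, that $\kappa(D_i)\ge\kappa>0$ for all $i$, and that $q>l+l/\kappa$. Then $X\setminus\bigcup_iD_i$ contains no Zariski dense set of integral points and no Zariski dense entire curve.}

\vskip0.2cm
For ample divisors he also conjectured that all sets of integral points are finite when $q>2l$ \cite[Conjecture 5.4A]{L}. Building on the method of P. Corvaja and U. Zannier \cite{CZ}, he proved the following.

\vskip0.2cm
\noindent
\textbf{Theorem C} (cf. \cite{L}). {\it If the $D_i$ are big and $q>2ln$, then integral points and entire curves in $X\setminus\bigcup_iD_i$ are not Zariski dense. If the $D_i$ are ample and $q>2ln$, then every set of integral points is finite.}

\vskip0.2cm
Later work gave the following sufficient conditions, for $n\ge2$:
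\begin{itemize}
\item 2009, P. Autissier \cite{A1}: $q\ge ln$ for degeneracy, if the $D_i$ are big and semiample and no two have a common component.
\item 2011, P. Autissier \cite{A2}: $q\ge2n$ for degeneracy, if the $D_i$ are ample and in general position and $X$ is Cohen--Macaulay.
\item 2020, G. Heier and A. Levin \cite{HL1}: $q\ge2n^2$ for finiteness, if the $D_i$ are ample and in general position.
\end{itemize}
Quantitative forms of such results are due to S. Hussein and M. Ru \cite{HR} and to M. Ru and P. Vojta \cite{RV}. There are also bounds which depend on the Picard number; see \cite{NW,HL1}. The difficulty with finiteness is that general position is lost on subvarieties.

Our purpose is to decide Conjecture B and to find the counterpart of Theorem A for divisors of arbitrary big and nef classes. The answer to the first question is negative.

\begin{theorem}\label{T1}
Let $2\le\kappa\le n$ and $l>\kappa$ be integers. There are a smooth projective toric variety $X$ of dimension $n$ over $\Q$ and
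$$q=2l-\kappa+1$$
effective globally generated divisors of Iitaka dimension $\kappa$ on $X$, no $l+1$ of which have a common point, whose complement contains a Zariski dense set of integral points and a Zariski dense entire curve.
\end{theorem}

Since $q-l-l/\kappa=(l-\kappa)(1-1/\kappa)>0$, both assertions of Conjecture B fail whenever $l>\kappa\ge2$. Taking $\kappa=n$ also disproves the conjectures for big divisors \cite[Conjectures 5.3A, 5.3B]{L}. The smallest example consists of five big and nef divisors on a surface, with $l=3$. Note that $2l-\kappa+1$ is Nochka's constant for $\P^\kappa$.

In these examples many divisors share a subvariety of small codimension. The number $l$ does not detect this, but $\Delta$ does. In terms of $\Delta$ there is an exact answer.

\begin{theorem}\label{T2}
Let $D_1,\ldots,D_q$ be nef, with distributive constant $\Delta$. Let $L$ be a big and nef Cartier divisor on $X$, and let $\epsilon>0$.

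{\rm (a)} For every holomorphic curve $f:\C\to X$ with Zariski dense image,
$$\Bigl\|\ \sum_{i=1}^q\frac{L^n}{2n\,L^{n-1}\cdot D_i}\,m_f(r,D_i)\le(\Delta+\epsilon)T_f(r,L).$$

{\rm (b)} Over a number field, for almost all $x$,
$$\sum_{i=1}^q\frac{L^n}{2n\,L^{n-1}\cdot D_i}\,m_S(x,D_i)\le(\Delta+\epsilon)h_L(x).$$
\end{theorem}

\begin{corollary}\label{C3}
Let $D_1,\ldots,D_q$ be big and nef, and let $\epsilon>0$. For $f$ as above, and for almost all $x$, respectively,
$$\Bigl\|\ \sum_{i=1}^q\frac{m_f(r,D_i)}{T_f(r,D_i)}\le2n\Delta+\epsilon,\qquad\sum_{i=1}^q\frac{m_S(x,D_i)}{h_{D_i}(x)}\le2n\Delta+\epsilon.$$
In particular, integral points and entire curves in $X\setminus\bigcup_iD_i$ are not Zariski dense if $q>2n\Delta$. For all positive integers $n$ and $\Delta$, the constant $2n\Delta$ in the two inequalities is optimal, even for ample divisors.
\end{corollary}

We make two remarks.
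\begin{itemize}
\item The coefficient in Theorem \ref{T2} is Autissier's lower bound for the constant $\beta(L,D_i)$. So for $\Delta=1$ and Cohen--Macaulay $X$, the theorem follows from \cite{A2,RV}.
\item Heier and Levin \cite{HL2} point out that it is not clear how to extend their inequalities from Seshadri constants to beta constants. Theorem \ref{T2} gives such an extension for nef divisors, with this lower bound in place of $\beta(L,D_i)$.
\end{itemize}

Our last theorem returns to the number $l$. It lowers the order of magnitude in Theorem C from $ln$ to $l\sqrt n$.

\begin{theorem}\label{T4}
Let $D_1,\ldots,D_q$ be big. Suppose that either
\begin{itemize}
\item[(i)] the $D_i$ are semiample and $q^2>\dfrac{8nl}{n+1}(t_1+\cdots+t_n)$, or
\item[(ii)] $q^2>\dfrac{8n^2l^2}{n+1}$, which holds in particular if $q\ge l\sqrt{8n}$.
\end{itemize}
Then $X\setminus\bigcup_iD_i$ contains no Zariski dense entire curve. Over a number field, there is a proper Zariski closed set, independent of the field and of $S$, which contains all but finitely many points of every set of $S$-integral points.
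\end{theorem}

\begin{corollary}\label{C5}
Let $D_1,\ldots,D_q$ be ample. Every set of $S$-integral points on $X\setminus\bigcup_iD_i$ is finite if $q\ge l\sqrt{8n}$, or if the $D_i$ are in general position and
$$q>\min\Bigl\{2n^{3/2},\ \frac{(n+1)^2}{2}\Bigr\}.$$
\end{corollary}

We do not reach Levin's conjectural bound $2l$ for ample divisors, and we do not decide Conjecture B for $\kappa=1$ or for $l\le\kappa$.

The proof of Theorem A replaces the hypersurfaces by generic linear combinations, and $\Delta$ measures what is lost. Divisors of different classes have no linear combinations. For Theorem \ref{T2} we use instead a degeneration of $X$, and we bound the average codimension of the subvarieties over which its components lie (Lemma \ref{L2}). For Theorem \ref{T4} we apply Quang's replacement to products of the defining sections (Lemma \ref{L3}).

\section{Notation and auxiliary results}

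\noindent
{\bf 2.1. Proximity functions and heights.} We write $m_f(r,D)$ and $T_f(r,D)$ for the proximity and characteristic functions of $f$, and $m_S(x,D)$ and $h_D(x)$ for the proximity function and the absolute height of $x$; see \cite{V,RV}. Up to bounded terms they are additive in $D$ and functorial. For effective $D$ we normalize $m_S(x,D)\ge0$. If $x$ runs through a set of $S$-integral points on $X\setminus D$, then $m_S(x,D)=h_D(x)+O(1)$.

Let $A$ be ample and $D$ big. By Kodaira's lemma and Northcott's theorem, there is a constant $C$, independent of the field and of $S$, such that
\begin{equation}\label{comp}
C^{-1}h_A(x)\le h_D(x)\le Ch_A(x)\quad\text{for almost all }x.
\end{equation}
If $D$ is also effective, we may assume that $m_S(x,D)\le Ch_A(x)$ for almost all $x$. Moreover, bounded terms can be absorbed into $\epsilon h_D(x)$. The same statements hold for a Zariski dense curve $f$ and large $r$.

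\vskip0.2cm
\noindent
{\bf 2.2. Volumes.} Let $Y$ be a smooth complex projective variety of dimension $d$. For a big $\Q$-divisor $\xi$ and a prime divisor $G$, we write $\mathbf B_+(\xi)$ for the augmented base locus and $\vol_{Y|G}(\xi)$ for the restricted volume. By definition, $\vol_{Y|G}(\xi)\le\vol(\xi|_G)$. The following is due to S. Boucksom, C. Favre and M. Jonsson.

\begin{theorem}[see \cite{BFJ}]\label{BFJ}
The volume is of class $C^1$ on the big cone of $Y$. Write its derivative at $\xi$ in the direction $\eta$ as $d\,\langle\xi^{d-1}\rangle\cdot\eta$.
\begin{itemize}
\item[(a)] We have $\langle\xi^{d-1}\rangle\cdot\eta\ge0$ if $\eta$ is effective, and $\langle\xi^{d-1}\rangle\cdot\eta=\xi^{d-1}\cdot\eta$ if $\xi$ is nef.
\item[(b)] If $\eta$ is nef, then $\langle\xi^{d-1}\rangle\cdot\eta$ does not decrease when an effective class is added to $\xi$.
\item[(c)] If $\xi$ is rational and $G$ is a prime divisor, then $\langle\xi^{d-1}\rangle\cdot G=\vol_{Y|G}(\xi)$. This number vanishes if $G\subset\mathbf B_+(\xi)$.
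\end{itemize}
\end{theorem}

Suppose that $G$ is smooth, and fix algebraic local coordinates at a point of $G$. For a nonzero section $\sigma$ on $G$, let $\nu(\sigma)\in\Z^{d-1}$ be the lexicographically smallest exponent in its Taylor series. Let $K(\xi)$ be the closure of the set of points $\nu(\sigma|_G)/N$, where $\sigma\in H^0(Y,N\xi)$, $\sigma|_G\ne0$, and $N\xi$ is integral. Multiplication of sections gives
\begin{equation}\label{sum}
K(\xi)+\epsilon K(\xi')\subset K(\xi+\epsilon\xi')\qquad(\epsilon\in\Q_{>0}).
\end{equation}

\begin{theorem}[{see \cite[\S2.4]{LM}}]\label{LM}
If $\xi$ is big and $G\not\subset\mathbf B_+(\xi)$, then $\vol_{Y|G}(\xi)$ is $(d-1)!$ times the Euclidean volume of $K(\xi)$.
\end{theorem}

\noindent
{\bf 2.3. Beta constants.} Let $L$ be a big Cartier divisor on $X$. Let $E$ be a prime divisor \textit{over} $X$, that is, on a resolution $X'\to X$. We omit the notation for pullbacks, and compute sections and volumes on $X'$. Set
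\begin{equation}\label{beta}
\beta(L,E)=\lim_{N\to\infty}\frac{\sum_{j\ge1}h^0(NL-jE)}{N\,h^0(NL)}=\frac1{\vol(L)}\int_0^\infty\vol(L-yE)\,dy.
\end{equation}
We use the theorem of Ru and Vojta in the following case. The independence of the exceptional set from the field and from $S$ is recorded in \cite[\S3]{RTW}.

\begin{theorem}[see \cite{RV}]\label{RV}
Let $X'$ be smooth and projective, let $\sum E$ be a simple normal crossing divisor on $X'$, let $L$ be big, and let $\epsilon>0$. Then
$$\sum_E\beta(L,E)\,m_S(x,E)\le(1+\epsilon)h_L(x)$$
for almost all $x$. For every Zariski dense curve $f:\C\to X'$,
$$\Bigl\|\ \sum_E\beta(L,E)\,m_f(r,E)\le(1+\epsilon)T_f(r,L).$$
\end{theorem}

\begin{lemma}\label{red}
Let $L$ be big and let $w_1,\ldots,w_q\in\R$. Suppose that $\beta(L,E)\ge\sum_iw_i\ord_E(D_i)$ for every prime divisor $E$ over $X$. Then, for every $\epsilon>0$ and almost all $x$,
$$\sum_iw_i\,m_S(x,D_i)\le(1+\epsilon)h_L(x).$$
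The corresponding inequality holds for Zariski dense entire curves.
\end{lemma}

\begin{proof}
Take a log resolution of $\sum D_i$. After enlarging $k$, it is defined over $k$, together with the components $E$ of the pullback of $\sum D_i$. Entire curves and points outside a proper closed set lift to it. Up to bounded terms,
$$\sum_iw_im_S(x,D_i)=\sum_E\Bigl(\sum_iw_i\ord_E(D_i)\Bigr)m_S(x,E)\le\sum_E\beta(L,E)m_S(x,E).$$
Now apply Theorem \ref{RV}. The analytic case is the same.
\end{proof}

\section{Distributive constant and lemmas on beta constants}

In this section we work over $\C$. The divisors $D_i$ are nef, and $L$ is big and nef. For a prime divisor $E$ over $X$ we put
$$c_i=\ord_E(D_i),\qquad |c|=\sum_ic_i,\qquad p_i=\frac{n\,L^{n-1}\cdot D_i}{L^n}.$$
The $p_i$ are positive rational numbers. Indeed, $L$ is $\Q$-linearly equivalent to an ample $\Q$-divisor $A$ plus an effective one, so $L^{n-1}\cdot D_i\ge A^{n-1}\cdot D_i>0$.

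The first lemma plays the role that summation by parts plays in \cite[Lemma 3.1]{Q}. We write $y^+=\max\{y,0\}$.

\begin{lemma}\label{L1}
Let $\gamma_1,\ldots,\gamma_q$ and $\Delta$ be positive numbers. Let $\Phi$ be a $C^1$ function near $\R^q_{\ge0}$ with $\Phi(0)=0$. Suppose that
\begin{equation}\label{hyp}
\sum_{i=1}^q\Bigl(1-\frac{\partial_i\Phi(\theta)}{\gamma_i}\Bigr)^+\le\Delta\sum_{i=1}^q\theta_i\qquad\text{for all }\theta\in\R^q_{\ge0}.
\end{equation}
Then $\sup_{\R^q_{\ge0}}\Phi\ge\frac1{2\Delta}\sum_i\gamma_i$.
\end{lemma}

\begin{proof}
The function $\rho(y)=\sum_i(1-y/\gamma_i)^+$ decreases strictly from $q$ to $0$ on $[0,\max\gamma_i]$. For $0\le s\le q/\Delta$, define $g(s)$ in this interval by $\rho(g(s))=\Delta s$.

If $\sum\theta_i=s$, then $\partial_i\Phi(\theta)\ge g(s)$ for some $i$. Otherwise the left side of \eqref{hyp} would exceed $\rho(g(s))$, the inequality being strict in a term with maximal $\gamma_i$. Hence the continuous function
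$$\Psi(s)=\max\Bigl\{\Phi(\theta):\ \theta\in\R^q_{\ge0},\ \sum\theta_i=s\Bigr\}$$
has lower right derivative at least $g(s)$. Therefore
$$\Psi(q/\Delta)\ge\int_0^{q/\Delta}g(s)\,ds=\frac1\Delta\int_0^\infty\rho(y)\,dy=\frac1{2\Delta}\sum_i\gamma_i.\qedhere$$
\end{proof}

The next lemma is the key to Theorem \ref{T2}. The numbers $\mu_G$ in its proof are the masses of a non-Archimedean Monge--Amp\`ere measure, as in \cite{BHJ}, but we only use the facts stated in Section 2.

\begin{lemma}\label{L2}
For every prime divisor $E$ over $X$,
$$\beta(L,E)\ge\frac1{2\Delta}\sum_{i=1}^q\frac{c_i}{p_i}.$$
\end{lemma}

\begin{proof}
Discarding divisors does not increase $\Delta$, so we may assume that all $c_i$ are positive. Put $\gamma_i=c_i/p_i$.

Let $E$ lie on the resolution $X'$, and let $z$ be the coordinate on $\P^1$. On $X'\times\P^1$ consider the ideals
$$\mathfrak a_i=\cO(-D_i)+\cO\bigl(-c_i(X'\times\{0\})\bigr).$$
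Choose a log resolution $Y\to X'\times\P^1$ of these ideals which is an isomorphism over $\P^1\setminus\{0\}$. We may assume that the fibre $Y_0=\sum_Gb_GG$ over $0$ has smooth components. Write $\mathfrak a_i\cO_Y=\cO(Z_i-c_iY_0)$. Then
\begin{equation}\label{Zi}
Z_i=\sum_G\bigl(c_ib_G-\ord_GD_i\bigr)^+G.
\end{equation}
The line bundle $\cO(D_i+Z_i)$ is a quotient of $\cO(c_iY_0)\oplus\cO(D_i)$. Hence $D_i+Z_i$ is nef.

The divisor $L+Y_0$ is nef, of volume $(n+1)L^n$. For $\theta\in\R^q_{\ge0}$ define
$$\xi_\theta=L+Y_0+\sum_i\frac{\theta_i}{p_i}Z_i,\qquad\Phi(\theta)=\frac{\vol(\xi_\theta)}{(n+1)L^n}-1.$$
Each $\xi_\theta$ is big, so $\Phi$ is $C^1$, and $\Phi(0)=0$. By Lemma \ref{L1}, it suffices to prove \eqref{hyp} and the inequality $\Phi\le\beta(L,E)$. By continuity we may fix a rational $\theta$. We write $\xi=\xi_\theta$.

\vskip0.1cm
Step 1. We prove that $\Phi(\theta)\le\beta(L,E)$. For divisible $N$, a section of $N\xi$ is a rational section of $NL$ with poles only on $Y_0$. So it is a finite sum $\sum_{j\ge0}\sigma_jz^{-j}$ with $\sigma_j\in H^0(X',NL)$. Consider the valuation
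$$v\Bigl(\sum_j\sigma_jz^{-j}\Bigr)=\min_j(\ord_E\sigma_j-j).$$
We have $v(Y_0)=1$ and $v(\mathfrak a_i)=c_i$, hence $v(Z_i)=0$. Thus every section of $N\xi$ has $v\ge-N$, that is, $\ord_E\sigma_j\ge j-N$ for all $j$. It follows that
$$h^0(Y,N\xi)\le(N+1)h^0(NL)+\sum_{j\ge1}h^0(NL-jE).$$
By \eqref{beta}, $\vol(\xi)\le(n+1)L^n(1+\beta(L,E))$, as claimed.

\vskip0.1cm
Step 2. Let $W_G\subset X$ be the image of $G$, and let $j_G$ be its codimension in $X$. Put
$$\mu_G=\frac{b_G\,\langle\xi^n\rangle\cdot G}{L^n}\ge0.$$
Since $Y_0$ is nef, Theorem \ref{BFJ}(a),(b) gives
\begin{equation}\label{mass}
\sum_G\mu_G=\frac{\langle\xi^n\rangle\cdot Y_0}{L^n}\ge\frac{(L+Y_0)^n\cdot Y_0}{L^n}=1.
\end{equation}
If $W_G\not\subset\supp D_i$, the coefficient of $G$ in \eqref{Zi} is $c_ib_G$. Hence
$$\partial_i\Phi(\theta)=\frac{\langle\xi^n\rangle\cdot Z_i}{p_iL^n}\ge\gamma_i\sum_{W_G\not\subset\supp D_i}\mu_G\ge\gamma_i\Bigl(1-\sum_{W_G\subset\supp D_i}\mu_G\Bigr).$$
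By the definition of the distributive constant, $W_G$ lies in at most $\Delta j_G$ of the divisors. So the left side of \eqref{hyp} is at most $\Delta\sum_G\mu_Gj_G$. It remains to prove that
\begin{equation}\label{codim}
\sum_G\mu_Gj_G\le\sum_i\theta_i.
\end{equation}

\vskip0.1cm
Step 3. Let $H$ be an ample $\Q$-divisor on $Y$, and set
$$B=\sum_i\frac{\theta_i}{p_i}D_i,\qquad A=H+\sum_i\frac{\theta_i}{p_i}(D_i+Z_i).$$
Then $A$ is ample and $A-\xi=H+B-L-Y_0$. We claim that for every $G$ and every rational $\epsilon>0$,
\begin{equation}\label{grow}
\langle(\xi+\epsilon A)^n\rangle\cdot G\ge(1+\epsilon)^{j_G}\langle\xi^n\rangle\cdot G.
\end{equation}
By Theorem \ref{BFJ}, we may assume that $G\not\subset\mathbf B_+(\xi)$. Then also $G\not\subset\mathbf B_+(\xi+\epsilon A)$.

Write $j=j_G$. Take a general point $w\in W_G$, so that $W_G$ is smooth at $w$ and $G\to W_G$ is smooth over a neighbourhood of $w$. Let $F$ be a connected component of the fibre over $w$. It is smooth of dimension $j$, and it maps to a point of $X\times\P^1$. Therefore $B$, $L$ and $Y_0$ are trivial on $F$, and
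$$A|_F\sim_\Q(\xi+H)|_F.$$
At a point $x\in F$, choose local coordinates $(u_1,\ldots,u_{n-j},y_1,\ldots,y_j)$ on $G$, in this order, where the $u$'s are local coordinates of $W_G$ at $w$. Write points of $\R^n$ accordingly as $(a,b)\in\R^{n-j}\times\R^j$. We show that
\begin{equation}\label{proj}
(a,b)\in K(\xi)\ \Longrightarrow\ (0,b)\in K(A).
\end{equation}

Let $\sigma\in H^0(Y,N\xi)$ satisfy $\nu(\sigma|_G)=(a,b)$. Near $F$, each locus $\{u_1=\cdots=u_s=0\}$ is smooth, with a single component containing $F$. Divide $\sigma|_G$ by $u_1^{a_1}$ and restrict to $u_1=0$, then divide by $u_2^{a_2}$ and restrict to $u_2=0$, and so on. This gives a nonzero section $\sigma'$ of $N\xi|_F$ with smallest exponent $b$. Let $e$ be large and divisible, and multiply $\sigma'^{\,e}$ by a section of $eNH|_F$ which does not vanish at $x$. We obtain a section of $eNA|_F$ with smallest exponent $eb$. Since $A$ is ample and $e$ is large, this section extends to $Y$. The restriction of the extension to $G$ has $\nu=(0,eb)$. Dividing by $eN$ and taking closures proves \eqref{proj}.

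By \eqref{sum} and \eqref{proj}, $K(\xi+\epsilon A)$ contains the image of $K(\xi)$ under the map $(a,b)\mapsto(a,(1+\epsilon)b)$. Now \eqref{grow} follows from Theorems \ref{LM} and \ref{BFJ}(c).

\vskip0.1cm
Step 4. Multiply \eqref{grow} by $b_G$ and sum over $G$. The divisor $Y_0$ is linearly equivalent to the fibre $Y_1\cong X'$, and the restriction of $\xi+\epsilon A$ to $Y_1$ is the nef divisor $L+\epsilon B+\epsilon H|_{Y_1}$. Using \eqref{mass} and Theorem \ref{BFJ}(c), we get
$$L^n\Bigl(1+\epsilon\sum_G\mu_Gj_G\Bigr)\le\vol_{Y|Y_1}(\xi+\epsilon A)\le\bigl(L+\epsilon B+\epsilon H|_{Y_1}\bigr)^n.$$
Subtract $L^n$, divide by $\epsilon$, and let first $\epsilon$ and then $H$ tend to $0$. This gives
$$\sum_G\mu_Gj_G\le\frac{n\,L^{n-1}\cdot B}{L^n}=\sum_i\theta_i,$$
which is \eqref{codim}. The lemma is proved.
\end{proof}

In the remaining two lemmas, the line bundles $\cO(D_i)$ are globally generated, and $L=\sum_iD_i$ is big. We put
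$$\bar t=\frac{t_1+\cdots+t_n}{n+1},\qquad\varphi_E(y)=\frac{\vol(L-yE)}{L^n}.$$
The choice of $P_0,\ldots,P_n$ below follows the replacement of hypersurfaces in \cite[Lemma 3.2]{Q}.

\begin{lemma}\label{L3}
There are $u_1,\ldots,u_q\ge0$ with $\sum_iu_i\le\bar t$ such that, for every prime divisor $E$ over $X$,
$$\int_0^{|c|}(1-\varphi_E(y))\,dy\le\sum_iu_ic_i.$$
\end{lemma}

\begin{proof}
Let $s_i$ be the section of $\cO(D_i)$ which defines $D_i$. For $b\in\{0,\ldots,N\}^q$, we say that a section of $NL$ is \textit{of type $b$} if it is divisible by $\prod_is_i^{N-b_i}$. Types add under multiplication, and every section of $NL$ is of type $(N,\ldots,N)$. We write $|b|=\sum_ib_i$.

Put $t_0=0$. For $0\le j\le n$, let $\Lambda_j\subset H^0(X,L)$ be spanned by the sections of the types $b$ with $|b|\le t_j$. Suppose that a point lies exactly on the $D_i$ with $i\in\Gamma$, where $\sharp\Gamma\le t_j$. Choose $g_i\in H^0(X,D_i)$ not vanishing there. Then $\prod_{i\notin\Gamma}s_i\prod_{i\in\Gamma}g_i$ belongs to $\Lambda_j$ and does not vanish at the point. So every base point of $\Lambda_j$ lies on more than $t_j$ divisors, and the base locus has codimension greater than $j$.

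We can therefore choose successively $P_j\in\Lambda_j$ which does not vanish identically on any component of $\{P_0=\cdots=P_{j-1}=0\}$. Then $P_0,\ldots,P_n$ have no common zero. They define a generically finite morphism $X\to\P^n$ of degree $\delta=L^n$.

Since $L$ is big, a basis of $\C(X)$ over $\C(\P^n)$ can be written as $r_1/r_0,\ldots,r_\delta/r_0$ with sections $r_\alpha$ of some $N_0L$. For $N>N_0$, the sections
\begin{equation}\label{basis}
P_0^{e_0}\cdots P_n^{e_n}\,r_\alpha\qquad(e_0+\cdots+e_n=N-N_0,\ 1\le\alpha\le\delta)
\end{equation}
of $NL$ are linearly independent. Their number $M$ is asymptotic to $L^nN^n/n!$.

Each section \eqref{basis} is a sum of sections of types $b$ with $|b|\le\sum_je_jt_j+qN_0$. Expanding the exterior product of all the sections \eqref{basis}, we can select one summand from each so that the selected sections are linearly independent. Let $b^1,\ldots,b^M$ be their types. The average of each $e_j$ is $(N-N_0)/(n+1)$. Hence the vector
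$$u^{(N)}=\frac1{NM}\sum_{m=1}^Mb^m$$
has nonnegative coordinates whose sum is at most $\bar t+qN_0/N$. Let $u$ be a limit of a subsequence of the $u^{(N)}$. It does not depend on $E$.

A section of type $b$ vanishes along $E$ to order at least $N|c|-b\cdot c$, and this number lies between $0$ and $N|c|$. Thus
$$\sum_{j=1}^{N|c|}h^0(NL-jE)\ge\sum_{m=1}^M\bigl(N|c|-b^m\cdot c\bigr)=NM\bigl(|c|-u^{(N)}\cdot c\bigr).$$
Dividing by $NM$ and passing to the limit gives $\int_0^{|c|}\varphi_E\ge|c|-u\cdot c$.
\end{proof}

\begin{lemma}\label{L4}
With $u_i$ as in Lemma \ref{L3}, every prime divisor $E$ over $X$ satisfies
$$\beta(L,E)\ge\sum_{i=1}^q\Bigl(1+\frac1{4lp_i}-2u_i\Bigr)c_i.$$
\end{lemma}

\begin{proof}
We may assume that $|c|>0$. Write $\varphi=\varphi_E$ and $\tau=\max_ic_i/p_i$. The centre of $E$ on $X$ lies in every $D_i$ with $c_i>0$. So at most $l$ of the $c_i$ are nonzero, and
\begin{equation}\label{tau}
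\tau\ge\frac1l\sum_i\frac{c_i}{p_i}.
\end{equation}
Choose $i$ with $\tau=c_i/p_i$. The divisor $D_i-c_iE$ is effective and $D_i$ is nef. As long as $L-yE$ is big, Theorem \ref{BFJ} gives
$$-\varphi'(y)=\frac{n\langle(L-yE)^{n-1}\rangle\cdot E}{L^n}\le\frac{n\langle(L-yE)^{n-1}\rangle\cdot D_i}{c_iL^n}\le\frac{p_i}{c_i}=\frac1\tau.$$
Hence $\varphi$ decreases from $\varphi(0)=1$ to $0$ and is Lipschitz with constant $1/\tau$. Put $a=\varphi(|c|)$. Then $|c|\ge\tau(1-a)$, and
$$I_-:=\int_0^{|c|}(1-\varphi)\ge\frac{\tau(1-a)^2}2,\qquad I_+:=\int_{|c|}^\infty\varphi\ge\frac{\tau a^2}2.$$
In particular $I_++I_-\ge\tau/4$. Therefore
$$\beta(L,E)=|c|+I_+-I_-\ge|c|+\frac\tau4-2I_-.$$
The assertion follows from \eqref{tau} and Lemma \ref{L3}.
\end{proof}

\section{Second main theorem, subspace theorem and degeneracy}

We write the proofs for points, with $m_i=m_S(x,D_i)$ and $h_i=h_{D_i}(x)$. The same arguments apply to a Zariski dense entire curve, with $m_i=m_f(r,D_i)$ and $h_i=T_f(r,D_i)$. We fix an ample divisor $A$ on $X$.

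\begin{proof}[{\bf Proof of Theorem \ref{T2}}]
By Lemma \ref{L2}, the hypothesis of Lemma \ref{red} holds with $w_i=1/(2\Delta p_i)$. Multiplying its conclusion by $\Delta$ gives the theorem.
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{C3}}]
Let $a\in\Z_{>0}^q$ and $L=\sum a_iD_i$. Then $\sum a_ip_i=n$. By the Cauchy--Schwarz inequality and Theorem \ref{T2}, almost all $x$ satisfy
\begin{equation}\label{CS}
\Bigl(\sum_i\sqrt{a_im_i}\Bigr)^2\le n\sum_i\frac{m_i}{p_i}\le\Bigl(2n\Delta+\frac\epsilon2\Bigr)\sum_ia_ih_i.
\end{equation}
By Section 2.1, for almost all $x$ the point $(y,z)$ with coordinates $y_i=m_i/h_A(x)$ and $z_i=h_i/h_A(x)$ lies in a fixed box $[0,C]^q\times[C^{-1},C]^q$. Let $\mathcal K$ be the compact subset of this box on which $\sum y_i/z_i\ge2n\Delta+\epsilon$.

At a point of $\mathcal K$, the choice $a_i=y_i/z_i^2$ gives
$$\Bigl(\sum_i\sqrt{a_iy_i}\Bigr)^2>\Bigl(2n\Delta+\frac\epsilon2\Bigr)\sum_ia_iz_i.$$
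By continuity and homogeneity, this holds for some $a\in\Z^q_{>0}$ throughout a neighbourhood of the point. Finitely many such neighbourhoods cover $\mathcal K$. Applying \eqref{CS} to the corresponding vectors $a$, we see that $(y,z)\notin\mathcal K$ for almost all $x$. This is the required inequality. For integral points we have $m_i=h_i+O(1)$, so the assertion on degeneracy follows.

We now prove optimality. Let $X=(\P^1)^n$ and $q=2n\Delta$. Let $F_1,\ldots,F_q$ list the $2n$ divisors $\{x_j=0\}$ and $\{x_j=\infty\}$, each $\Delta$ times. Put $D_i=NF_i+H_i$, where the $H_i$ are general of type $(1,\ldots,1)$. The $D_i$ are ample. A subvariety which lies in $j_1$ of the $2n$ coordinate divisors and in $j_2$ of the $H_i$ has codimension at least $j_1+j_2$. It lies in at most $\Delta j_1+j_2$ of the $D_i$. Hence the distributive constant of the family is $\Delta$.

Choose $\alpha_1,\ldots,\alpha_n\in\C$ of modulus $1$ and linearly independent over $\Q$. The curve $f(\zeta)=(e^{\alpha_1\zeta},\ldots,e^{\alpha_n\zeta})$ is Zariski dense, and
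$$m_f(r,D_i)\ge\frac{Nr}\pi-O(1),\qquad T_f(r,D_i)=\frac{(N+n)r}\pi+O(1).$$
Its total defect is at least $2n\Delta\,N/(N+n)$. Similarly, let $k=\Q$ and $S=\{2,\infty\}$. The points $(2^{e_1},\ldots,2^{e_n})$ with $0<\max e_j\le2\min e_j$ are Zariski dense, and they satisfy $m_i/h_i\ge N/(N+2n)-o(1)$. Letting $N\to\infty$ completes the proof.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{T4}}]
We first reduce (ii) to (i). Choose $N$ and a resolution $X'\to X$ on which the moving part of each linear system $|ND_i|$ is free and big. Subtracting the fixed part from the divisor $ND_i$ leaves an effective, globally generated, big divisor $D_i'\le ND_i$. At most $l$ of the $D_i'$ pass through any point of $X'$. So all the numbers $t_j$ of the new family are at most $l$, and (i) holds for it. Integral points outside a proper closed set and Zariski dense entire curves lift to $X'\setminus\bigcup D_i'$.

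Now assume (i), that is, $q^2/(4nl)>2\bar t$. After passing to multiples, the $D_i$ are globally generated. Choose $\eta>0$ with
\begin{equation}\label{eta}
\frac{q^2}{4nl}>(1+\eta)(2\bar t+\eta q).
\end{equation}
Let $C$ satisfy \eqref{comp} for all the $D_i$, and put $M=C/\eta$. For almost all $x$, the numbers $h=Mh_A(x)$ and $a_i=\lceil h/h_i\rceil$ satisfy
\begin{equation}\label{bal}
1\le a_i\le CM+1,\qquad h\le a_ih_i\le(1+\eta)h.
\end{equation}
Only finitely many vectors $a$ occur, and they lie in a finite set independent of the field and of $S$. So it suffices to consider one vector $a$.

Apply Lemmas \ref{L4} and \ref{red} to the family $a_1D_1,\ldots,a_qD_q$ and to $L=\sum a_iD_i$. This family has the same numbers $t_j$. For almost all $x$ we obtain
$$\sum_i\Bigl(1+\frac1{4lp_i}-2u_i\Bigr)a_im_i\le(1+\eta)\sum_ia_ih_i.$$
Here $\sum u_i\le\bar t$ and $\sum p_i=n$, so that $\sum1/p_i\ge q^2/n$. On a set of integral points we have $m_i=h_i+O(1)$. Using \eqref{bal}, we deduce that
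$$\frac{q^2}{4nl}\,h-2(1+\eta)\bar t\,h\le\eta(1+\eta)qh+O(1).$$
By \eqref{eta}, $h$ is bounded, and Northcott's theorem applies. For a Zariski dense entire curve omitting the $D_i$, the same argument bounds $T_f(r,A)$ outside a set of finite measure, which is impossible.
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{C5}}]
Suppose that a set of integral points is infinite. Let $V$ be an irreducible component of its Zariski closure, of dimension $d\ge1$. Then $V$ is geometrically irreducible and is not contained in any $D_i$. The restrictions $D_i|_V$ are ample, and integral points are dense in $V$. If $q\ge l\sqrt{8n}$, this contradicts Theorem \ref{T4}(ii) on $V$.

Now let the $D_i$ be in general position. A subvariety of codimension $j$ in $V$ has codimension $n-d+j$ in $X$. So the invariants of the family $\{D_i|_V\}$ satisfy
$$t_j\le n-d+j,\qquad l\le n,\qquad\Delta\le n-d+1.$$
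Corollary \ref{C3} gives $q\le2d(n-d+1)\le(n+1)^2/2$. Theorem \ref{T4}(i) gives
$$q^2\le\frac{8dn}{d+1}\Bigl(d(n-d)+\frac{d(d+1)}2\Bigr)\le4n\bigl(n^2-(n-d)^2\bigr)\le4n^3.$$
Together these contradict the hypothesis on $q$.
\end{proof}

\section{Counterexamples to the Main Conjectures}

We use a lemma of D. Gale \cite{G}. For completeness we include the known proof by the moment curve; see also \cite{M}.

\begin{lemma}\label{Gale}
Let $l\ge\kappa\ge1$ and $q=2l-\kappa+1$. Put $v_i=(-1)^i(1,i,\ldots,i^{\kappa-1})\in\Z^\kappa$ for $1\le i\le q$. For every nonzero $e\in\R^\kappa$, at most $l$ indices satisfy $\langle v_i,e\rangle\le0$.
\end{lemma}

\begin{proof}
We have $\langle v_i,e\rangle=(-1)^iP(i)$ for a nonzero polynomial $P$ of degree less than $\kappa$. Suppose that $J=\{i:(-1)^iP(i)\le0\}$ has more than $l$ elements. Its complement then has at most $l-\kappa$ elements. So $J$ contains at least $q-1-2(l-\kappa)=\kappa$ pairs of consecutive integers. Hence it contains elements $i_0<\cdots<i_\kappa$ of alternating parity. In the Lagrange identity
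$$\sum_{s=0}^\kappa\frac{P(i_s)}{\prod_{s'\ne s}(i_s-i_{s'})}=0,$$
the terms are all nonnegative or all nonpositive. Thus $P$ has $\kappa+1$ zeros, a contradiction.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{T1}}]
It suffices to treat the case $n=\kappa$. The general case follows by taking the product with $(\P^1)^{n-\kappa}$ and pulling back the divisors.

By Lemma \ref{Gale}, the $(l+1)$-st smallest of the numbers $\langle v_i,e\rangle$ is a positive continuous function of $e$ on the unit sphere. So there is an integer $N\ge2$ such that, for every unit vector $e$, at most $l$ indices satisfy $N\langle v_i,e\rangle\le1$. Let $\varepsilon_1,\ldots,\varepsilon_n$ be the standard basis, and put
$$Q_i=\operatorname{conv}\{0,Nv_i+\varepsilon_1,\ldots,Nv_i+\varepsilon_n\},\qquad\psi_i(e)=-\min_{y\in Q_i}\langle y,e\rangle\ge0.$$
The determinant of the $n$ nonzero vertices of $Q_i$ is congruent to $1$ modulo $N$. Hence $Q_i$ is a lattice simplex of dimension $n$. If $e$ is a unit vector with $N\langle v_i,e\rangle>1$, then $\psi_i(e)=0$. Therefore
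\begin{equation}\label{few}
\sharp\{i:\psi_i(e)>0\}\le l\qquad\text{for every }e\in\R^n.
\end{equation}

We use standard facts on toric varieties \cite{CLS}. Choose a smooth projective fan which refines the normal fans of all the $Q_i$, and let $X$ be the associated toric variety over $\Q$. For a ray $\rho$, let $e_\rho$ be its primitive generator and $E_\rho$ the corresponding prime divisor. Define
$$D_i=\sum_\rho\psi_i(e_\rho)E_\rho.$$
This divisor is effective, and its polytope is $Q_i$. It is globally generated, and $D_i^n=n!\vol(Q_i)>0$. So $\kappa(D_i)=n$.

A nonempty intersection of some of the $D_i$ is closed and invariant under the torus. It therefore contains the fixed point of some maximal cone $\sigma$. This point lies on $D_i$ only if $\psi_i$ is positive on some ray of $\sigma$. Since $\psi_i$ is linear and nonnegative on $\sigma$, it is then positive on the whole interior of $\sigma$. By \eqref{few}, this happens for at most $l$ indices. Thus no $l+1$ of the $D_i$ have a common point.

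Finally, $X\setminus\bigcup_iD_i$ contains the torus $\mathbb G_m^n$. The points $(2^{a_1},\ldots,2^{a_n})$, with $a_j\in\Z$, form a Zariski dense set of $S$-integral points for $S=\{2,\infty\}$. If $\alpha_1,\ldots,\alpha_n\in\C$ are linearly independent over $\Q$, then $\zeta\mapsto(e^{\alpha_1\zeta},\ldots,e^{\alpha_n\zeta})$ is a Zariski dense entire curve in the torus. The theorem is proved.
\end{proof}

\end{document}
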